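\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\M}{\mathcal M}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Tc}{\mathcal T}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Deep resonances in high genus]{Deep resonances of hyperbolic surfaces of high genus and the Poisson zeta function}
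\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the limiting distribution of the resonances of a Weil--Petersson random hyperbolic surface with one cusp, as the genus grows. At any fixed distance from the critical line, the resonances converge to the reflected zeros of the zeta function of a Poisson process. We give a closed formula for the density of the limit at high energy, and determine the limit law of the width of the strip containing all resonances of the surface. This width stays random, so that deep resonances are not ergodic in the sense of random matrix theory.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of results}
Let $X=G\backslash\HH$ be a hyperbolic surface of genus $g$ with one cusp, normalized so that the stabilizer $G_\infty$ of $\infty$ is generated by $z\mapsto z+1$. The constant term of the Eisenstein series is $y^s+\varphi_X(s)y^{1-s}$, and the \emph{resonances} of $X$ are the poles $\rho$ of the scattering coefficient $\varphi_X$ in $\re s<1/2$. Since $\varphi_X(s)\varphi_X(1-s)=1$, the multiset
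\[
\Zc(X):=\{1-\rho:\ \rho \text{ a resonance of } X\}
\]
consists of the zeros of $\varphi_X$ in $\re s>1/2$.

For the modular surface, the resonances are the nontrivial Riemann zeros divided by two. In general, Selberg \cite{Selberg} showed that they lie in a vertical strip, which depends on $X$, and found the asymptotics of the sum of their distances to the critical line. Following Phillips and Sarnak \cite{PS}, resonances are regarded as the generic substitute for cusp forms, and Gutzwiller \cite{Gutzwiller} proposed such surfaces as a model of chaotic scattering. Random matrix theory is expected to describe the resonances whose distance to the critical line is comparable to the mean level spacing, here of order $1/g$, see \cite{FS}. We ask where the \emph{deep} resonances of a typical surface lie, meaning those at a distance of order one.

We sample $X$ from the moduli space $\M_{g,1}$ by the Weil--Petersson probability measure, with expectation $\E_g$. An event holds \emph{with high probability} if its probability tends to $1$ as $g\to\infty$. For this model, the phase of $\varphi_X$ on the critical line was estimated in \cite{LMS}, and the poles to the \emph{right} of the line are controlled by the spectral gap theorems of \cite{Huang,HHMTWZ}. We know of no earlier limit law for deep resonances.

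Let $\Pi=\{P_1<P_2<\dots\}$ be a Poisson process of unit intensity on $(0,\infty)$, and let
\[
\zeta_\Pi(s)=\sum_{j\ge1}P_j^{-s},\qquad \re s>1 .
\]
Kabluchko and Klimovsky \cite{KK}, in their work on the random energy model, showed that almost surely $\zeta_\Pi(s)-1/(s-1)$ continues holomorphically to $\re s>1/2$. Set
\begin{equation}\label{eq:Zdef}
B:=2\pi\area(X)=4\pi^2(2g-1),\qquad
Z_X(s):=\frac{B^s\,\Gamma(s)}{2\sqrt\pi\,\Gamma(s-\frac12)}\,\varphi_X(s).
\end{equation}
The zeros of $Z_X$ in $\re s>1/2$ are again the points of $\Zc(X)$.

\begin{thm}\label{thm:main}
Fix $\sigma_0>1/2$. With high probability $Z_X(s)-1/(s-1)$ is holomorphic in $\re s>\sigma_0$, and as $g\to\infty$ it converges in distribution to $\zeta_\Pi(s)-1/(s-1)$, in the topology of locally uniform convergence. Consequently $\Zc(X)$ converges in distribution, as a point process on $\{\re s>1/2\}$, to the zero set of $\zeta_\Pi$.
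\end{thm}

At high energy the density of the limit can be computed. Let $\vartheta_j$ be uniform on $[0,2\pi]$, independent of each other and of $\Pi$, and put $\zeta^*(s)=\sum_j e^{i\vartheta_j}P_j^{-s}$ for $\re s>1/2$.

\begin{thm}\label{thm:density}
In the double limit $g\to\infty$ followed by $\tau\to\infty$, the point process $\Zc(X)-i\tau$ converges in distribution to the zero set of $\zeta^*$. The intensity of this zero set at $\sigma+it$ is
\begin{equation}\label{eq:density}
D(\sigma)=\frac4\pi\sum_{n=1}^\infty\frac{n}{(4n^2\sigma^2-1)^2}.
\end{equation}
\end{thm}

Thus $D(\sigma)\sim \zeta(3)/(4\pi\sigma^4)$ as $\sigma\to\infty$, while $D(\frac12+\eta)\sim1/(4\pi\eta^2)$ as $\eta\to0$.

Our last result concerns all energies on a single surface. The edge of Selberg's strip is
\[
\sigma_X:=\sup\{\re s:\ s\in\Zc(X)\}.
\]

\begin{thm}\label{thm:strip}
As $g\to\infty$, $\sigma_X$ converges in distribution to the unique solution $\sigma_\Pi>1$ of
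\[
P_1^{-\sigma}=\sum_{j\ge2}P_j^{-\sigma}.
\]
\end{thm}

The variable $\sigma_\Pi$ is finite but unbounded. Up to a factor of $2$, it was introduced by Str\"ombergsson and S\"odergren \cite{SS} to describe the zero-free half-plane of a random Epstein zeta function, and they computed its distribution. Since $\sigma_\Pi$ is not constant, moving up in energy on one surface does not reproduce the ensemble. This contrasts with the ergodicity found by Rudnick and Wigman \cite{RW} for the variance of eigenvalue counts.

We treat only one cusp, and we make no claim about resonances whose distance to the critical line shrinks with $g$.

\subsection{Method of proof}
The plan is taken from \cite{RW}. There a spectral statistic is written as a continuous functional of the length spectrum, the length spectrum is replaced by its Poisson limit, due to Mirzakhani and Petri \cite{MP}, and the calculation is done in the Poisson model. For us the role of the trace formula is played by the Dirichlet series of $\varphi_X$, a sum over the geodesics running from the cusp back to the cusp.

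Two new difficulties arise. First, the shortest such geodesics have length about $\log g$, so their Poisson law does not follow from \cite{MP}. We prove it in \S\ref{sec:poisson}, by identifying the leading term of the Weil--Petersson measure with Haar measure on tuples in $\PSL_2(\R)$. Formulas of this kind go back to Witten \cite{Witten}, and a related change of variables appears in \cite{AM2}.

Second, the functional is not continuous: the series diverges in the strip $1/2<\re s\le1$, and we must show that long geodesics cancel. In \S\ref{sec:cancel} we prove that $\varphi_X$ has size at most $g^{-1/2+\epsilon}$ just to the right of the critical line. For this we use the polynomial method of Chen, Garza-Vargas, Tropp and van Handel \cite{CGTV}, which was brought to moduli space by Hide, Macera and Thomas \cite{HMT}. Expansions in $1/g$ of a fixed order suffice for our purpose.

\section{Outline of the proof of the main result}\label{sec:outline}

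\begin{notation}
An \emph{arc} is an unoriented geodesic of $X$ with both ends in the cusp. Oriented arcs correspond to the nontrivial double cosets in $G_\infty\backslash G/G_\infty$. For a representative $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ with $c>0$ we write $c(\alpha)=c$, and call
\[
\theta^+=a/c,\qquad \theta^-=-d/c\qquad\text{in }\R/\Z
\]
the \emph{ends} of the arc $\alpha$. We put
\[
x_\alpha=c(\alpha)^2/B,\qquad \Xi_X=\{x_\alpha\}_\alpha,\qquad R_\pm=g^{1/2\pm1/100}.
\]
\end{notation}

As $G$ is torsion free, each arc has two distinct orientations. The classical Dirichlet series \cite[Chapter 3]{Iwaniec} therefore reads, for $\re s>1$,
\begin{equation}\label{eq:dirichlet}
\varphi_X(s)=2\sqrt\pi\,\frac{\Gamma(s-\frac12)}{\Gamma(s)}\sum_\alpha c(\alpha)^{-2s},
\qquad Z_X(s)=\sum_{x\in\Xi_X}x^{-s}.
\end{equation}

Theorem \ref{thm:main} rests on two propositions. The first, proved in \S\ref{sec:poisson}, says that $\Xi_X$ is Poisson up to a small power of $g$.

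\begin{prop}\label{prop:poisson}
There is a set $\Gc=\Gc(X)$ of arcs with $R_-\le c\le R_+$ such that:
\begin{enumerate}[(a)]
\item With high probability, $\Gc$ contains every arc with $c\le R_+$.
\item For $m\ge1$, $1\le K\le R_+^2/B$, and measurable $f$ supported in $[R_-^2/B,K]^m$ with $|f|\le1$,
\[
\E_g\Big[\sum_{\substack{\alpha_1,\dots,\alpha_m\in\Gc\\ \text{distinct}}}f(x_{\alpha_1},\dots,x_{\alpha_m})\Big]=\int f\,dx+O_m(K^mg^{-1/10}).
\]
\end{enumerate}
\end{prop}

For $0<\eta<1/10$, let $\Ec_\eta$ be the event that $\varphi_X$ has no pole in $(\frac12+\eta,1)$. The second proposition is proved in \S\ref{sec:cancel}.

\begin{prop}\label{prop:cancel}
For every $\epsilon>0$, uniformly in $t\in\R$,
\[
\E_g\left[\one_{\Ec_\eta}\,|\varphi_X(\tfrac12+3\eta+it)|^2\right]\ll_{\eta,\epsilon}(1+|t|)^6g^{-1+\epsilon}.
\]
\end{prop}

We compare $Z_X$ and $\zeta_\Pi$ through truncated sums. Fix a smooth $\chi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Its Mellin transform $\widetilde\chi(w)=\int_0^\infty\chi(x)x^{w-1}dx$ continues to the plane with a single pole, at $w=0$ with residue $1$, and decays rapidly in vertical strips. For a point configuration $\Xi$ define the entire function
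\[
M_K(s;\Xi)=\sum_{x\in\Xi}x^{-s}\chi(x/K)-K^{1-s}\widetilde\chi(1-s)-\frac1{s-1}.
\]
For $K\ge K_0\ge1$ and $f_s(x)=x^{-s}\left(\chi(x/K)-\chi(x/K_0)\right)$ we have
\begin{equation}\label{eq:increment}
M_K(s;\Xi)-M_{K_0}(s;\Xi)=\sum_{x\in\Xi}f_s(x)-\int_0^\infty f_s(x)\,dx .
\end{equation}
When $\Xi=\Pi$ and $\sigma=\re s>1/2$, the mean square of \eqref{eq:increment} is $\int|f_s|^2$. Letting $K\to\infty$, and identifying the limit for $\sigma>1$, gives
\begin{equation}\label{eq:poistail}
\E\Big|\zeta_\Pi(s)-\frac1{s-1}-M_{K_0}(s;\Pi)\Big|^2\le\frac{K_0^{1-2\sigma}}{2\sigma-1}.
\end{equation}
Such mean square bounds also control suprema over compact sets, because the functions are holomorphic.

In \S\ref{sec:conclude} we use Proposition \ref{prop:cancel} to replace $Z_X$ by a sum of length $g^{1/100}$, and Proposition \ref{prop:poisson} to shorten it to bounded length. At that point the Continuous Mapping theorem applies.

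\section{Background on scattering and on moduli space}\label{sec:background}

\subsection{The scattering coefficient}
The following facts are in \cite[Chapter 6]{Iwaniec}. We have $|\varphi_X|=1$ on $\re s=1/2$, and $\varphi_X$ is bounded for $\re s\ge1/2$, $|\im s|\ge1$. Its poles in $\re s\ge1/2$ are simple and finite in number, $1=s_0>s_1>\dots>1/2$, with residues $r_j>0$ and $r_0=1/\area(X)$. In particular $Z_X$ has residue $1$ at $s=1$.

The residues of the Eisenstein series at the $s_j$ are orthogonal eigenfunctions, with eigenvalue $\lambda_j=s_j(1-s_j)$, squared norm $r_j$ and constant term $r_jy^{1-s_j}$. Bessel's inequality for the indicator function of the region $1<y<2$ of the cusp gives
\begin{equation}\label{eq:residues}
\sum_jr_j\le2 .
\end{equation}
By Huang \cite{Huang}, or He, Hide, Macera, Thomas, Wu and Zhang \cite{HHMTWZ}, for every $\epsilon>0$ a random $X\in\M_{g,1}$ has with high probability no $L^2$-eigenvalue in $(0,\frac14-\epsilon)$. Hence
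\begin{equation}\label{eq:gap}
\Prob(\Ec_\eta)\to1\qquad(g\to\infty).
\end{equation}

\subsection{Horoballs}
By Shimizu's lemma $c(\alpha)\ge1$, so the $G$-translates of $\{y>1\}$ are disjoint. If a lift of $\alpha$ joins two of these horoballs, labelled $i$ and $j$, their distance is $2\log c(\alpha)$, and we write $c_{ij}=c(\alpha)$. We use two identities, see \cite{Penner}. The horocyclic distance at $1$ between the geodesics $12$ and $13$ is $c_{23}/(c_{12}c_{13})$. If the geodesics $12$ and $34$ cross, then
\begin{equation}\label{eq:ptolemy}
c_{12}c_{34}=c_{13}c_{24}+c_{14}c_{23}.
\end{equation}
By the first identity, the ends of arcs with $c\le R$ are at least $R^{-2}$ apart, so there are at most $R^2$ such arcs.

\subsection{Volumes and subsurfaces}
Let $V_{g,n}(\ell)$ be the Weil--Petersson volume of $\M_{g,n}(\ell)$, a polynomial in the boundary lengths \cite{Mirzakhani}. Write $V_{g,n}=V_{g,n}(0)$ and $|\ell|=\sum\ell_i$. For fixed $n$ and $k$, Mirzakhani and Zograf \cite{MZ} proved, with a universal constant $C_V$, that
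\begin{equation}\label{eq:MZ}
V_{g,n}=C_V\frac{(2g-3+n)!\,(4\pi^2)^{2g-3+n}}{\sqrt g}\Big(1+\sum_{i=1}^k\frac{e_n^{(i)}}{g^i}+O(g^{-k-1})\Big).
\end{equation}
Anantharaman and Monk \cite[Corollary 1.4]{AM1} proved that
\begin{equation}\label{eq:AM}
\frac{V_{g,n}(\ell)}{V_{g,n}}=\sum_{i=0}^k\frac{f_n^{(i)}(\ell)}{g^i}+O\Big(\frac{(1+|\ell|)^{3k+1}e^{|\ell|/2}}{g^{k+1}}\Big),
\end{equation}
where $f_n^{(0)}(\ell)=\prod_i\frac{\sinh(\ell_i/2)}{\ell_i/2}$ and each $f_n^{(i)}$ is at most a polynomial times $e^{|\ell|/2}$. Moreover $V_{g,n}(\ell)\le V_{g,n}e^{|\ell|/2}$, see \cite[\S2]{AM1}.

By a \emph{subsurface} $Y\subset X$ we mean a connected open subsurface which contains the cusp and is bounded by simple closed geodesics. Two of its boundary components may be the same geodesic of $X$. If $Y$ has genus $h$ and $b$ boundary components, its \emph{complexity} is $j(Y)=2h-1+b$, which is minus its Euler characteristic. Let $|\partial Y|$ be the total length of the $b$ components. We call $Y$ \emph{ordinary} if they are distinct in $X$ and $X\setminus Y$ is connected.

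Let $W(Y)$ depend only on the isometry class of $Y$. Mirzakhani's integration formula \cite{Mirzakhani}, in the form used in \cite{AM2}, gives
\begin{equation}\label{eq:integration}
\E_g\Big[\sum_{Y\text{ of type }(h,b)}W(Y)\Big]=\frac1{b!}\int\Big(\int_{\M_{h,b+1}(0,\ell)}W\,d\Vol\Big)d\Phi_g(\ell),
\end{equation}
where
\[
d\Phi_g(\ell)=\frac1{V_{g,1}}\sum_{\text{patterns}}\ \prod_IV_{g_I,|I|}(\ell_I)\prod_{i=1}^b\ell_i\,d\ell_i .
\]
A pattern is a topological type of complement, that is, a partition of $\{1,\dots,b\}$ into blocks $I$ together with genera $g_I$. Volumes are orbifold volumes. For an annulus, $V_{0,2}(\ell_i,\ell_{i'})$ stands for $\ell_i^{-1}$ times the Dirac mass on $\ell_i=\ell_{i'}$.

\begin{lem}\label{lem:volumes}
Fix $h,b$ and $k\ge j:=2h-1+b$. The following hold on $\{|\ell|\le T\}$, for $T\ge1$ and $g$ large, with $C$ and the implied constants depending only on $h,b,k$.
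\begin{enumerate}[(i)]
\item $\Phi_g$ has mass $O(T^Ce^{T/2}g^{-j})$. There are signed measures $\Phi^{(i)}$, independent of $g$ and $T$, such that $\Phi_g-\sum_{i=j}^kg^{-i}\Phi^{(i)}$ has total variation $O(T^Ce^{T/2}g^{-k-1})$.
\item The ordinary pattern has density
\[
B^{-j}\prod_i2\sinh(\ell_i/2)+O(T^Ce^{T/2}g^{-j-1}).
\]
\item For $t\ge0$, the other patterns give the set $\{\min\ell_i\ge t\}$ mass
\[
O\big(T^Ce^{T/2}g^{-j}(g^{-1}+e^{-t})\big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Put $N=2g-1$. The non-annular components of a pattern have Euler characteristics $-N_1,\dots,-N_q$, where $N_1\ge\dots\ge N_q\ge1$ have sum $N-j$. Let $d=N_2+\dots+N_q$, so that $d\le(1-1/b)(N-j)$. There are $O((d+1)^b)$ patterns with a given $d$. For each of them \eqref{eq:MZ} gives
\[
\frac{\prod V_{g_I,|I|}}{V_{g,1}}\ll\frac{(N-j-d-1)!\,d!}{(N-1)!}\ll g^{-j}\binom{N-j-1}{d}^{-1},
\]
the product being over the non-annular components. So for fixed $d_0$, the patterns with $d\ge d_0$ have total mass $O(T^Ce^{T/2}g^{-j-d_0})$.

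The patterns with $d\le k$ are bounded in number. Each has one component of genus $g-O(1)$, and its other components do not depend on $g$. Expanding by \eqref{eq:MZ} and \eqref{eq:AM} proves (i).

For the ordinary pattern the volume ratio above is $B^{-j}(1+O(1/g))$, which gives (ii). Any other pattern either has $d\ge1$ or contains an annulus $\{i,i'\}$. In the latter case the factor $e^{(\ell_i+\ell_{i'})/2}$ is absent from the bound. This gives (iii).
\end{proof}

As $V_{h,b+1}(0,\ell)$ is a polynomial, it follows that
\begin{equation}\label{eq:count}
\E_g\,\#\{Y:\ j(Y)=j,\ |\partial Y|\le T\}\ll_jT^Ce^{T/2}g^{-j}.
\end{equation}
The same bound holds if each $Y$ is weighted by the number of subsurfaces $Y_0\subset Y$ with $|\partial Y_0|\le T$. Indeed, by the integration formula on $Y$, the integral of this weight over the moduli space of $Y$ is $O(T^C)$.

\section{Poisson statistics for arcs: Proof of Proposition \ref{prop:poisson}}\label{sec:poisson}

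\subsection{Isolated arcs}
Put $\delta=g^{-1/4}$. Call an arc \emph{isolated} if $R_-\le c\le R_+$ and each of its ends is at distance greater than $\delta$ from all other ends of arcs with $c\le R_+$. We let $\Gc$ be the set of isolated arcs.

\begin{lem}\label{lem:cross}
Suppose that $\alpha$ and $\beta$ cross, where $\alpha=\beta$ is allowed. Then there is an arc $\beta'$ with $c(\beta')<\max(c(\alpha),c(\beta))$. If $c(\alpha),c(\beta)\ge R_-$, we may take $\beta'$ to have an end at a positive distance less than $\delta$ from an end of $\alpha$ or $\beta$.
\end{lem}

\begin{proof}
Take crossing lifts $12$ and $34$. By \eqref{eq:ptolemy}, one of $c_{13},c_{24}$ and one of $c_{14},c_{23}$ is less than $\max(c_{12},c_{34})$. These two geodesics form a triangle with $12$ or $34$, and we relabel it as $123$. The horocyclic distances at the vertices $1$ and $2$ have product $c_{12}^{-2}$, so one of them is at most $1/c_{12}$. Finally $1/R_-<\delta$.
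\end{proof}

In particular, isolated arcs are simple and pairwise disjoint.

\subsection{Separated tuples}
Call parameters $(c_i,\theta_i^+,\theta_i^-)_{i\le m}$ \emph{separated} if $R_-\le c_i\le R_+$ and the $2m$ points $\theta_i^\pm\in\R/\Z$ are more than $\delta$ apart. Let $\gamma_i\in\PSL_2(\R)$ have these parameters, and let $H$ be generated by the $\gamma_i$ and $z\mapsto z+1$.

\begin{lem}\label{lem:ford}
For separated parameters and large $g$:
\begin{enumerate}[(i)]
\item $H$ is discrete, and free on these generators. Its convex core $Y$ has one cusp and geodesic boundary. The arcs $\alpha_i$ of the $\gamma_i$ are simple and disjoint, and $Y$ retracts onto their union with the cusp neighbourhood.
\item The $\alpha_i$ are the only arcs of $Y$ with $c\le R_+$.
\item Every boundary component of $Y$ has length at least $2\log(R_-\delta/2)$.
\end{enumerate}
\end{lem}

\begin{proof}
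The closed isometric discs, with centres $\theta_i^\pm+\Z$ and radii $1/c_i<\delta/2$, are disjoint. By Poincar\'e's theorem their exterior, modulo $\Z$, is a fundamental domain. In it, $\alpha_i$ consists of the vertical half-lines above the two discs of $\gamma_i$. This gives (i).

Let $\gamma=\gamma_i^{\pm1}$, and let $\gamma w$ be a reduced word with $w\notin G_\infty$. Then $w\infty$ lies in one of the discs, but not in the one centred at $\gamma^{-1}\infty$. Hence
\[
c(\gamma w)=c(\gamma)\,c(w)\,|w\infty-\gamma^{-1}\infty|\ge c(w)R_-\delta/2 .
\]
Since $R_-^2\delta/2>R_+$, we get (ii). Similarly, when a cyclically reduced word is applied to its attracting fixed point, each letter $\gamma_i^{\pm1}$ acts with derivative at most $(2/R_-\delta)^2$. This gives (iii).
\end{proof}

An $m$-tuple of oriented arcs of $X$ is \emph{admissible} if its parameters are separated and the arcs are simple and disjoint. A regular neighbourhood of the arcs and the cusp then has fundamental group $H$. So the interior of $Y$ is a subsurface of $X$, of complexity $m$. By (ii), it determines the tuple up to order and orientations.

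\subsection{The Weil--Petersson measure in terms of the parameters}
The topology of the neighbourhood, marked by the arcs, is determined by the cyclic order $\mathfrak o$ of the $2m$ ends. Let $\Tc_{\mathfrak o}$ be the Teichm\"uller space of this marked surface, with one cusp and with geodesic boundary of arbitrary lengths $\ell$. Normalize $\theta_1^-=0$. The remaining $3m-1$ parameters determine the point of $\Tc_{\mathfrak o}$. By Lemma \ref{lem:ford}, all separated parameters with cyclic order $\mathfrak o$ occur.

\begin{lem}\label{lem:haar}
On $\Tc_{\mathfrak o}$ we have
\[
d\Vol_Y\prod_i2\sinh(\ell_i/2)\,d\ell_i=4c_1\,dc_1\,d\theta_1^+\prod_{i=2}^m4c_i\,dc_i\,d\theta_i^+\,d\theta_i^- .
\]
\end{lem}

\begin{proof}
If $m=1$, then $Y$ is a pair of pants. With $v=\theta_1^+\in(0,1)$, the traces of its boundary curves give
\begin{equation}\label{eq:pants}
2\cosh(\ell_1/2)=c_1v,\qquad2\cosh(\ell_2/2)=c_1(1-v).
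\end{equation}
The left side of the asserted identity is then $4\,d(c_1v)\,d(c_1(1-v))=4c_1\,dc_1\,dv$.

For the inductive step, note that
\[
d\mu=4\,\frac{da\,dc\,dd}{|c|}=4c\,dc\,d\theta^+d\theta^-
\]
is a Haar measure on $\PSL_2(\R)$. Put
\[
a_p=\begin{pmatrix}e^{p/2}&0\\0&e^{-p/2}\end{pmatrix},\qquad
k_u=\begin{pmatrix}\cosh\frac u2&\sinh\frac u2\\ \sinh\frac u2&\cosh\frac u2\end{pmatrix}.
\]
Substituting the entries of $a_pk_ua_q$, $u>0$, gives $d\mu=\sinh u\,du\,dp\,dq$.

The surface $Y$ is obtained from the surface $Y_0$ of the first $m-1$ arcs by gluing a pair of pants along one or two boundary components. The arc $\alpha_m$ crosses these pants in the homotopy class of a simple orthogeodesic, of length $u$ say. Thus $\gamma_m=h_1a_pk_ua_qh_2$. Here $h_1,h_2$ depend only on $Y_0$, and $p,q$ are, up to sign, the positions of the feet of the orthogeodesic on $\partial Y_0$.

Fix $Y_0$. By Wolpert's formula \cite{Wolpert}, the volume form is Lebesgue measure in Fenchel--Nielsen coordinates. So it suffices to prove that
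\begin{equation}\label{eq:step}
\prod_{\text{new}}2\sinh(z/2)\,dz\prod_{\text{glued}}dt=\prod_{\text{glued}}2\sinh(\ell/2)\cdot\sinh u\,du\,dp\,dq ,
\end{equation}
where $z$ runs over the new boundary lengths, and $(\ell,t)$ over the lengths and twists of the glued components. We use the trigonometric formulas of \cite[Chapter 2]{Buser}.

Suppose two components are glued, of lengths $\ell,\ell'$. The twists are $p$ and $q$, up to signs and additive terms which depend only on $Y_0$ and the lengths. The hexagon formula
\[
\cosh\tfrac z2=\sinh\tfrac\ell2\sinh\tfrac{\ell'}2\cosh u-\cosh\tfrac\ell2\cosh\tfrac{\ell'}2
\]
gives $2\sinh\frac z2\,dz=4\sinh\frac\ell2\sinh\frac{\ell'}2\sinh u\,du$, which is \eqref{eq:step}.

Suppose one component is glued, and the feet divide it into segments of lengths $v$ and $\ell-v$. The twist is $p$, in the same sense, and $dp\,dq=dp\,dv$. The pentagon formula gives
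\[
\cosh\tfrac z2=\sinh\tfrac u2\sinh\tfrac v2,\qquad\cosh\tfrac{z'}2=\sinh\tfrac u2\sinh\tfrac{\ell-v}2 .
\]
Hence $4\sinh\frac z2\sinh\frac{z'}2\,dz\,dz'=2\sinh\frac\ell2\sinh u\,du\,dv$, which is again \eqref{eq:step}.
\end{proof}

\subsection{Proof of part (b)}
Call an admissible tuple \emph{crowded} if some further arc $\beta$ with $c(\beta)\le R_+$ has an end within $\delta$ of an end of the tuple. By Lemma \ref{lem:cross}, the admissible tuples which are not crowded are exactly the tuples of distinct isolated arcs, each taken with its $2^m$ orientations.

We consider only tuples with all $x_{\alpha_i}\le K$. The boundary of the regular neighbourhood runs twice along each arc, so
\[
|\partial Y|\le T:=2m\log(BK)+2,\qquad e^{T/2}\ll(gK)^m,\qquad T\ll\log g .
\]
We say that a tuple is ordinary if $Y$ is.

\subsubsection{Ordinary tuples}
The topological tuples with a given cyclic order and with connected complement form a single orbit of the mapping class group. The stabilizer of such a tuple consists of the mapping classes supported on the complement, including the boundary twists. By the integration formula, the expected sum of $f$ over ordinary admissible tuples is therefore
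\[
\sum_{\mathfrak o}\int_{\Tc_{\mathfrak o}}f\,\one_{\text{separated}}\,\frac{V_{g',b}(\ell)}{V_{g,1}}\,d\Vol_Y\prod_i\ell_i\,d\ell_i ,
\]
where $(g',b)$ is the type of the complement.

Apply Lemma \ref{lem:volumes}(ii). The separated region maps to moduli space at most $2^mm!$ to one, so the error term contributes $O(T^CK^m/g)$. By Lemma \ref{lem:haar}, and since $4c\,dc/B=2\,dx$, the main term is
\[
2^m\int f\,dx\cdot(1+O(\delta)),
\]
where $1+O(\delta)$ is the measure of the set of separated ends.

\subsubsection{Non-ordinary tuples}
By Lemmas \ref{lem:ford}(iii) and \ref{lem:volumes}(iii), their expected number is
\begin{equation}\label{eq:nonord}
\ll T^CK^m\left(g^{-1}+(R_-\delta)^{-2}\right)\ll K^mg^{-1/10}.
\end{equation}

\subsubsection{Crowded ordinary tuples}
By Lemma \ref{lem:ford}(ii), the arc $\beta$ leaves $Y$. Let $\widetilde Y$ be the lift of $Y$ which contains $\{y>1\}$. Its boundary consists of semicircles. These have diameter at most $1$, since they do not cross their integer translates.

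Lift $\beta$ to the vertical line over a point $\theta$ within $\delta$ of some $\theta_i^\pm$. This line leaves $\widetilde Y$ through one of the semicircles. As $\theta_i^\pm$ is a limit point of $H$, it does not lie under that semicircle, so one endpoint of the semicircle is within $\delta$ of $\theta$. The line therefore leaves $\widetilde Y$ at height at most $\sqrt\delta$.

It follows that $X\setminus Y$ contains a geodesic segment from $\partial Y$ to $\partial Y$ of length at most
\[
u_0=2\log R_+-\tfrac12\log(1/\delta).
\]
The shortest essential path of this kind is simple. Attaching to $Y$ the pair of pants which it determines, we get a subsurface $Y'\supset Y$ of complexity $m+1$ with $|\partial Y'|\le T+2u_0$. By the weighted form of \eqref{eq:count}, the expected number of crowded ordinary tuples is
\begin{equation}\label{eq:crowded}
\ll(\log g)^C(gK)^mR_+^2\delta^{1/2}g^{-m-1}\ll K^mg^{-1/10},
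\end{equation}
because $\frac1{50}-\frac18<-\frac1{10}$. Combining the three estimates and dividing by $2^m$ proves (b).

\subsection{Proof of part (a)}
By Lemma \ref{lem:cross}, an arc with minimal $c$ is simple. A simple arc lies in a pair of pants $Y$ as in \eqref{eq:pants}, for which $e^{|\partial Y|/2}\le c^2v(1-v)$. By \eqref{eq:count}, the probability that there is an arc with $c<R_-$, or a simple arc with $c\le R_+$ whose ends are within $\delta$ of each other, is
\[
\ll(\log g)^C\,(R_-^2+R_+^2\delta)/g\to0 .
\]

Exclude these events, and suppose that some arc with $c\le R_+$ is not isolated. Choose such an $\alpha$ with minimal $c$. It is simple, since otherwise Lemma \ref{lem:cross} would provide a shorter arc which is not isolated. Thus $\alpha$ is a crowded admissible $1$-tuple. By \eqref{eq:nonord} and \eqref{eq:crowded} with $m=1$ and $K=R_+^2/B$, this has probability $O(g^{1/50-1/10})$. \qed

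\section{Cancellation among long arcs: Proof of Proposition \ref{prop:cancel}}\label{sec:cancel}

\subsection{From a uniform bound to a bound in mean}
The next lemma shows that a sum over arcs which is bounded in every genus must be small in large genus.

\begin{lem}\label{lem:poly}
Let $A,\epsilon>0$ and $T=A\log g\ge1$. Let $w$ be a measurable function on $[1,\infty)$, vanishing for $c^2>e^T$, with $|w|\le e^{2T}$. Suppose that $S(X)=\sum_\alpha w(c(\alpha))$ satisfies $|S(X)|\le1$ for all surfaces with one cusp, of every genus. Then
\[
\E_g|S|^2\ll_{A,\epsilon}g^{-1+\epsilon}.
\]
\end{lem}

\begin{proof}
We may assume $\epsilon<1$. Keep $w$ and $T$ fixed, and let the genus $n$ vary. We claim that for each $k$ there is a polynomial $p(x)=\sum_{i=1}^ka_ix^i$, with no constant term, such that
\begin{equation}\label{eq:expansion}
\E_n|S|^2=p(1/n)+O_k(e^{9T}n^{-k-1}),\qquad n\ge n_0(k).
\end{equation}

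Expand $|S|^2$ as a sum over pairs of arcs. There are at most $e^{2T}$ terms, each of size at most $e^{4T}$. Given a pair, take a regular neighbourhood of the two arcs and the cusp, and fill in the complementary discs. The result is either $X$, or is isotopic to a subsurface $Y$ with $j(Y)\ge1$ and $|\partial Y|\le4T+2$.

The pairs which fill a given $Y$ contribute an amount $W(Y)$. It depends only on the isometry class of $Y$, and $|W(Y)|\le e^{6T}$. By \eqref{eq:integration} and Lemma \ref{lem:volumes}(i), the subsurfaces with $j(Y)\le k$ contribute the right side of \eqref{eq:expansion}.

Now suppose some pair fills a surface of complexity greater than $k$. Build the graph formed by the two arcs one edge at a time, starting from the cusp and keeping it connected. Each edge raises the complexity of the filled surface by at most one. So $X$ contains a subsurface of complexity exactly $k+1$ with boundary length at most $4T+2$. By \eqref{eq:count} this has probability $O_k(e^{3T}n^{-k-1})$, and all such pairs together contribute at most $e^{6T}$. This proves \eqref{eq:expansion}.

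Take $n_1=\lceil g^\epsilon\rceil$ and $k=\lceil9A/\epsilon\rceil$, so that $e^{9T}\le n_1^{k+1}$. Apply \eqref{eq:expansion} in the genera $n=ln_1$, $l=1,\dots,k$. Since $|S|\le1$, we get $p(1/ln_1)\ll1$. Solving this Vandermonde system gives $a_i\ll_kn_1^i$. Then \eqref{eq:expansion} with $n=g$ yields
\[
\E_g|S|^2\ll\sum_{i=1}^{k+1}(n_1/g)^i\ll g^{-1+\epsilon}. \qedhere
\]
\end{proof}

\subsection{An explicit formula}
For a function $F$ on $[0,\infty)$, set $\|F\|=\sup_{\lambda\ge0}(1+\lambda)|F(\lambda)|$ and
\[
\nu_X(F)=\frac1{2\pi}\int_{-\infty}^\infty\varphi_X(\tfrac12+it)F(\tfrac14+t^2)\,dt+\sum_jr_jF(\lambda_j).
\]
By \eqref{eq:residues}, every surface satisfies
\begin{equation}\label{eq:apriori}
|\nu_X(F)|\le3\|F\| .
\end{equation}
The integral is that of $\varphi_X(u)F(u(1-u))\,du/2\pi i$ along $\re u=1/2$. Taking $F_s(\lambda)=(\lambda-s(1-s))^{-1}$ and closing the contour to the right gives
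\begin{equation}\label{eq:resolvent}
\varphi_X(s)=(2s-1)\,\nu_X(F_s),\qquad\re s>1/2,\ s\ne s_j .
\end{equation}

\begin{lem}\label{lem:band}
Let $T=A\log g\ge 1$. Let $F$ be entire with $\|F\|<\infty$, and suppose that $\xi\mapsto F(\xi^2)$ has exponential type at most $T$. Then
\[
\E_g|\nu_X(F)|^2\ll_{A,\epsilon}\|F\|^2g^{-1+\epsilon}.
\]
\end{lem}

\begin{proof}
By Phragm\'en--Lindel\"of, $|(1+\xi^2)F(\xi^2)|\le\|F\|e^{T|\im\xi|}$. If $\xi^2=u(1-u)$ with $\re u\ge1/2$, then
\[
(\im\xi)^2=\tfrac12\left(|u(u-1)|+\re(u^2-u)\right)\le(\re u)^2 .
\]
We may therefore move the contour to $\re u=\sigma\ge2$. The residues cancel the sum over $j$, and \eqref{eq:dirichlet} gives $\nu_X(F)=\sum_\alpha w(c(\alpha))$, where
\[
w(c)=\frac1{2\pi i}\int_{(\sigma)}2\sqrt\pi\,\frac{\Gamma(u-\frac12)}{\Gamma(u)}\,c^{-2u}F(u(1-u))\,du
\]
does not depend on $X$. We have $w(c)\ll\|F\|(e^T/c^2)^\sigma$, uniformly for $\sigma\ge2$. Taking $\sigma=2$ bounds $w$ by $O(\|F\|e^{2T})$, and letting $\sigma\to\infty$ shows that $w(c)=0$ for $c^2>e^T$. By \eqref{eq:apriori}, Lemma \ref{lem:poly} applies to $w/(C\|F\|)$ for an absolute constant $C$.
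\end{proof}

\subsection{Away from the real axis}
Fix $t_0>0$, and let $s=\sigma+it$ with $\frac12+\eta\le\sigma\le1$ and $|t|\ge t_0$. Write $s(s-1)=\kappa^2$ with $\re\kappa>0$. Then $t_0\le|\kappa|\le|s|$ and $\im\kappa^2=(2\sigma-1)t$. Hence $\|F_s\|\ll|s|^2$, and
\[
\re\kappa\ge\frac{(2\sigma-1)|t|}{2|s|}\ge\kappa_0:=\frac{\eta t_0}{1+t_0}.
\]
Moreover
\[
F_s(\xi^2)=\frac1{2\kappa}\int_{-\infty}^\infty e^{-\kappa|v|}\cos(\xi v)\,dv .
\]

Let $T=\kappa_0^{-1}\log g$. Define $F$ by inserting in this integral an even smooth cutoff, equal to $1$ for $|v|\le T-1$ and to $0$ for $|v|\ge T$, with derivatives bounded independently of $T$. Two integrations by parts give
\[
\|F_s-F\|\ll|s|^2e^{-\kappa_0T}=|s|^2/g .
\]
We apply \eqref{eq:apriori} to $F_s-F$ and Lemma \ref{lem:band} to $F$. By \eqref{eq:resolvent},
\begin{equation}\label{eq:offaxis}
\E_g|\varphi_X(s)|^2\ll_{\eta,t_0,\epsilon}|s|^6g^{-1+\epsilon}.
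\end{equation}
With $t_0=\eta/2$, this proves the proposition for $|t|\ge\eta/2$.

\subsection{Near the real axis}
Let $\mathcal D$ be the closed disc of radius $\eta$ about $\frac12+3\eta$. On $\Ec_\eta$, all poles of $\varphi_X$ are at distance at least $\eta$ from $\mathcal D$. By \eqref{eq:resolvent} and \eqref{eq:residues}, $\one_{\Ec_\eta}\varphi_X$ is then holomorphic and $O_\eta(1)$ near $\mathcal D$. Therefore
\[
U(s)=\log\E_g\left[\one_{\Ec_\eta}|\varphi_X(s)|^2\right]
\]
is subharmonic, and $U\le O_\eta(1)$.

By \eqref{eq:offaxis}, $U\le(-1+\epsilon)\log g+O_{\eta,t_0,\epsilon}(1)$ on $\partial\mathcal D$, outside the part where $|\im s|<t_0$. Seen from any point of the concentric disc of radius $\eta/2$, that part has harmonic measure $O(t_0/\eta)$. Choosing $t_0$ small in terms of $\eta$ and $\epsilon$, we obtain $U\le(-1+2\epsilon)\log g+O_{\eta,\epsilon}(1)$ on the smaller disc. As $\epsilon$ is arbitrary, this completes the proof. \qed

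\section{The Poisson model at high energy: Proof of Theorem \ref{thm:density}}

Given Theorem \ref{thm:main}, it remains to study $\zeta_\Pi(s+i\tau)$ as $\tau\to\infty$.

\subsection{Convergence}
Given their number, the points of $\Pi$ in $(0,2K_0)$ are independent and uniform. If $P$ is uniform on an interval, then by the Riemann--Lebesgue lemma $(P,P^{-i\tau})$ converges in distribution to $(P,e^{i\vartheta})$, with $\vartheta$ uniform and independent of $P$. Also $\widetilde\chi(1-s-i\tau)\to0$ and $1/(s+i\tau-1)\to0$. Hence, for fixed $K_0$,
\[
M_{K_0}(s+i\tau;\Pi)\longrightarrow\sum_je^{i\vartheta_j}P_j^{-s}\chi(P_j/K_0)
\]
in distribution. The bound \eqref{eq:poistail} is uniform in $\tau$, and the same bound holds for the tail of $\zeta^*$. So $\zeta_\Pi(s+i\tau)\to\zeta^*(s)$ in distribution. The limit is almost surely not identically zero, and the zeros converge by Hurwitz's theorem.

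\subsection{The intensity}
Let $s=\sigma+it$. The Laplace functional of the Poisson process gives, for complex $\xi$,
\[
\E\,e^{i\re(\bar\xi\zeta^*(s))}=\exp\Big(-\int_0^\infty\left(1-J_0(|\xi|x^{-\sigma})\right)dx\Big)=e^{-C_\sigma|\xi|^{1/\sigma}},
\]
where
\[
C_\sigma=\int_0^\infty J_1(y)y^{-1/\sigma}dy=2^{-1/\sigma}\,\frac{\Gamma(1-\frac1{2\sigma})}{\Gamma(1+\frac1{2\sigma})}.
\]
Thus $\zeta^*(s)$ is an isotropic stable variable of index $1/\sigma$. It has a bounded density and finite moments of small positive order, so $\E\big|\log|\zeta^*(s)|\big|$ is locally bounded.

Using the Fourier transform of $|z|^{-p}$ in the plane, we find for $0<p<1$ that
\[
\E|\zeta^*(s)|^{-p}=b_p\,C_\sigma^{-p\sigma}\,\Gamma(1+p\sigma),
\]
where $b_p$ depends only on $p$. Differentiating at $p=0$ gives
\[
\E\log|\zeta^*(s)|=\sigma\,h\!\left(\frac1{2\sigma}\right)+(\text{an affine function of }\sigma),\qquad
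h(u)=\log\frac{\Gamma(1-u)}{\Gamma(1+u)}.
\]
The zero measure of $\zeta^*$ is $\frac1{2\pi}\Delta\log|\zeta^*|$. By Fubini's theorem, its mean has density
\[
\frac1{2\pi}\cdot\frac{1}{4\sigma^3}\,h''\!\left(\frac1{2\sigma}\right)
=\frac1{8\pi\sigma^3}\sum_{n\ge1}\left(\frac1{(n-\frac1{2\sigma})^2}-\frac1{(n+\frac1{2\sigma})^2}\right),
\]
which is \eqref{eq:density}. \qed

\section{The limit law of resonances: Concluding the proofs of Theorems \ref{thm:main} and \ref{thm:strip}}\label{sec:conclude}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a compact set $\mathcal K\subset\{\re s>\sigma_0\}$. Put $K=g^{1/100}$, so that $2K\le R_+^2/B$ for large $g$. Choose $\eta<1/10$ and $\epsilon$ so small that $a=\frac12+3\eta$ satisfies
\begin{equation}\label{eq:choice}
3\eta+\epsilon<(\sigma_0-a)/100 .
\end{equation}
By \eqref{eq:gap} we may work on $\Ec_\eta$, where $Z_X(s)-1/(s-1)$ is holomorphic for $\re s>\frac12+\eta$.

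Mellin inversion gives, for large $\sigma_1$,
\[
\sum_{x\in\Xi_X}x^{-s}\chi(x/K)=\frac1{2\pi i}\int_{(\sigma_1)}Z_X(u)K^{u-s}\widetilde\chi(u-s)\,du .
\]
Moving the contour to $\re u=a$, past the poles at $u=s$ and $u=1$, we get
\[
M_K(s;\Xi_X)-\Big(Z_X(s)-\frac1{s-1}\Big)=\frac1{2\pi i}\int_{(a)}Z_X(u)K^{u-s}\widetilde\chi(u-s)\,du .
\]
On this line $|Z_X(u)|\ll g^a|u|^{1/2}|\varphi_X(u)|$. By Proposition \ref{prop:cancel}, the supremum of the right side over $s\in\mathcal K$ has expectation on $\Ec_\eta$
\[
\ll g^{a-1/2+\epsilon}K^{a-\sigma_0},
\]
and this tends to zero by \eqref{eq:choice}.

Next fix $K_0\ge1$. By Proposition \ref{prop:poisson}(a), with high probability the sum in \eqref{eq:increment} may be restricted to $\Gc$. Squaring out and applying Proposition \ref{prop:poisson}(b) with $m=1,2$, we find, uniformly for $\sigma=\re s\ge\sigma_0$,
\[
\E_g\Big|\sum_{\alpha\in\Gc}f_s(x_\alpha)-\int f_s\Big|^2=\int|f_s|^2+O(K^2g^{-1/10})\le\frac{K_0^{1-2\sigma}}{2\sigma-1}+o(1).
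\]
Together, the last two estimates show that for every $\epsilon'>0$,
\begin{equation}\label{eq:approx}
\lim_{K_0\to\infty}\limsup_{g\to\infty}\Prob\Big(\sup_{s\in\mathcal K}\Big|Z_X(s)-\frac1{s-1}-M_{K_0}(s;\Xi_X)\Big|>\epsilon'\Big)=0 .
\end{equation}

By Proposition \ref{prop:poisson} and the method of factorial moments, $\Xi_X$ converges in distribution to $\Pi$ on $(0,\infty)$. The case $m=1$ also gives $\Prob(\min\Xi_X<x)\le x+o(1)$, so no points escape to $0$. The map $\Xi\mapsto M_{K_0}(\cdot\,;\Xi)$ depends continuously on the finitely many points below $2K_0$. The Continuous Mapping theorem thus gives $M_{K_0}(\cdot\,;\Xi_X)\to M_{K_0}(\cdot\,;\Pi)$ in distribution, jointly with $\Xi_X\to\Pi$.

By \eqref{eq:approx}, \eqref{eq:poistail} and \cite[Theorem 3.2]{Billingsley}, we conclude that
\begin{equation}\label{eq:joint}
\Big(\Xi_X,\ Z_X(s)-\frac1{s-1}\Big)\longrightarrow\Big(\Pi,\ \zeta_\Pi(s)-\frac1{s-1}\Big)
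\end{equation}
in distribution. The function $(s-1)\zeta_\Pi(s)$ equals $1$ at $s=1$, so it is not identically zero, and the zeros converge by Hurwitz's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strip}]
The function $\sum_{j\ge2}(P_1/P_j)^\sigma$ decreases from $\infty$ to $0$ on $(1,\infty)$, so $\sigma_\Pi$ is well defined. We use Kronecker's theorem, as is done for Epstein zeta functions in \cite{SS}.

Let $x_1\le x_2\le\dots$ be the points of $\Xi_X$. By \eqref{eq:joint} and Skorokhod's theorem, we may assume that almost surely $x_j\to P_j$ for each $j$, and $Z_X(\sigma)\to\zeta_\Pi(\sigma)$ locally uniformly for $\sigma>1$. Then also $\sum_{j>m}x_j^{-\sigma}\to\sum_{j>m}P_j^{-\sigma}$ for each $m$.

If $\sigma>\sigma_\Pi$, then for large $g$ we have $\sum_{j\ge2}(x_1/x_j)^\sigma<1$. So $Z_X$ has no zero in $\re s\ge\sigma$, and $\limsup\sigma_X\le\sigma_\Pi$.

For the lower bound, note that the $m$-tuples whose logarithms are linearly dependent over $\Q$ form a set of measure zero. Applying Proposition \ref{prop:poisson} to its indicator function shows that for each fixed $m$, the numbers $\log x_1,\dots,\log x_m$ are linearly independent with high probability.

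The function
\[
H(s)=P_1^{-s}-\sum_{j\ge2}P_j^{-s}
\]
vanishes at $\sigma_\Pi$. Take an arbitrarily small circle $\mathcal C\subset\{\re s>1\}$ about $\sigma_\Pi$, on which $|H|>4\epsilon$ for some $\epsilon>0$. Choose $m$ with $\sum_{j>m}|P_j^{-s}|<\epsilon$ on $\mathcal C$. For large $g$ we then have, on $\mathcal C$,
\[
\sum_{j>m}|x_j^{-s}|<\epsilon,\qquad\sum_{j\le m}|x_j^{-s}-P_j^{-s}|<\epsilon .
\]
Although $m$ depends on $\Pi$, it is bounded outside an event of arbitrarily small probability. So we may assume that $\log x_1,\dots,\log x_m$ are independent over $\Q$. Kronecker's theorem provides a real $\tau$ for which $x_1^{-i\tau}$ is as close as we wish to $1$, and $x_2^{-i\tau},\dots,x_m^{-i\tau}$ are as close as we wish to $-1$. For such a $\tau$,
\[
|Z_X(s+i\tau)-H(s)|<4\epsilon\qquad\text{on }\mathcal C .
\]
By Rouch\'e's theorem, $Z_X$ has a zero inside $\mathcal C+i\tau$. Hence $\sigma_X\to\sigma_\Pi$ in probability in this coupling, which proves the theorem.
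\end{proof}

\end{document}
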